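\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\calB}{\mathcal B}
\newcommand{\ms}[1]{\langle #1 \rangle}

\title{Non-universality in shuffle-exchange networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A switching network is \emph{rearrangeable}, or universal, if it can realise every permutation of its inputs. The shuffle-exchange conjecture, which goes back to Bene\v{s} in 1975, asserts that $2n-1$ shuffle-exchange stages on $2^n$ lines form such a network. We disprove it for every $n \ge 9$. We then show that for $n \ge 32$ even $2n$ stages are not enough, whatever the size of the switches. Consequently, the number of passes through the omega network needed to realise all permutations is exactly three. The counterexamples can be viewed as split and subdivided small bipartite templates, resembling those which Ferber and Nenadov used to build absorbers in random graphs.
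\end{abstract}

\section{Introduction}

One of the oldest questions in the theory of switching networks is how many layers of small switches are needed to connect $N$ inputs to $N$ outputs in every possible order. If the wiring between the layers may be chosen freely, the classical answer is the Bene\v{s} network \cite{benes65}, in which $2n-1$ layers of $k \times k$ switches realise all permutations of $N = k^n$ lines. Closely related structures, known as linking systems, have become a standard tool for embedding spanning graphs (see \cite{clz} and the references there).

The Bene\v{s} network changes its wiring from one layer to the next. It is natural to ask for a network which repeats a single wiring, since one physical layer can then be used over and over. The standard choice is the \emph{perfect shuffle}, popularised by Stone \cite{stone}. Given integers $k, n \ge 2$, label the lines by the words in $V = \mathbb{Z}_k^n$. The shuffle moves the first letter of each word to the end, after which each switch permutes the $k$ lines which differ only in their last letter. Accordingly, a \emph{stage} is a permutation of $V$ of the form
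$$
  x_1 x_2 \dots x_n \mapsto x_2 \dots x_n x',
$$
where the letter $x'$ may depend on the whole word $x$. Let $d(k,n)$ be the least $d$ such that every permutation of $V$ is a composition of $d$ stages. If $d$ stages suffice then so do $d+1$, as we can factor out one fixed stage.

It is well known that $d(k,n) \ge 2n-1$. The \emph{shuffle-exchange conjecture} states that
\begin{equation} \label{eq:conjecture}
  d(k,n) = 2n-1,
\end{equation}
that is, repeating one wiring costs nothing. It is a special case of a conjecture of Bene\v{s} \cite{benes75}, and most of the work on it concerns the binary case $k = 2$. For this case a sorting argument of Stone \cite{stone} gives a bound quadratic in $n$, and Parker \cite{parker} proved $d(2,n) \le 3n$. This was lowered to $3n-1$ by Wu and Feng \cite{wufeng}, and to $3n-4$ (for $n \ge 3$) by Varma and Raghavendra \cite{vr} and by Linial and Tarsi \cite{lt}. All upper bounds that we know of have the form $3n - O(1)$. Equality in \eqref{eq:conjecture} holds for $n = 2$, where the network is a Bene\v{s} network, and for $k = 2$ and $n \in \{3,4\}$ (see \cite{lt,ds}). A proof of the whole binary case was published by \c{C}am \cite{cam}, but Bao, Hwang and Li \cite{bhl} found it to be incomplete.

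In the other direction, a recent preprint\footnote{We cite this preprint from memory and have not been able to consult it. We recall it as being due to Chojecki (2026).} states that $d(k,3) = 6$ for $k \ge 3$. We claim no novelty for that case, and its proof may well overlap with ours. We know of no earlier counterexample with $k = 2$. Our first result, which also introduces the method, provides one.

\begin{theorem} \label{thm:conjecture}
  If $k = 2$ and $n \ge 9$, or $k \ge 3$ and $n \ge 3$, then $d(k,n) \ge 2n$.
\end{theorem}

One might suspect that \eqref{eq:conjecture} is merely off by one, as there is a good reason to single out $2n$. A block of $n$ stages is the \emph{omega network} of Lawrie \cite{lawrie}, which is isomorphic to the butterfly and has exactly one path from each input to each output. With $2n$ stages every packet can therefore travel via an arbitrary intermediate line. Parker's theorem says that three passes through the omega network realise every permutation, and the natural weak form of the conjecture is that two passes do. Our main result shows that this fails as well.

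\begin{theorem} \label{thm:main}
  If $k \ge 2$ and $n \ge 32$, then $d(k,n) \ge 2n+1$. In particular, the least number of passes through the omega network which suffices for all permutations is exactly three.
\end{theorem}

To our knowledge, no lower bound above $2n$ was known for any $k$ and $n$. The sufficiency of three passes is not new, and we include a short proof for all $k$ in the appendix. The permutations that we construct are explicit. For $k = 2$, the one in Theorem \ref{thm:main} differs by a single cycle of length $56$ from a map which rearranges whole subcubes of codimension $16$.

Our proofs resemble a step in the work of Ferber and Nenadov \cite[Section 5.1]{fn} on spanning universality in random graphs. They start from a bipartite template of Montgomery \cite{montgomery} whose perfect matchings behave in a prescribed way, but which is too dense for their host graph. They make it fit by \emph{splitting} its vertices and \emph{subdividing} its edges, two operations which preserve the behaviour of its matchings. Our constructions can be described by two analogous operations, with the opposite aim. Their template has a matching in every situation, whereas ours encodes requirements which cannot all be met, and the network inherits the contradiction. The absorbing and probabilistic parts of their argument have no counterpart here.

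In Section \ref{sec:prelim} we express a routing in terms of auxiliary bipartite graphs. Section \ref{sec:operations} develops splitting and subdivision in this setting. We prove Theorem \ref{thm:conjecture} in Section \ref{sec:warmup} and Theorem \ref{thm:main} in Section \ref{sec:main}, and close with some open problems.

\section{Notation and preliminaries} \label{sec:prelim}

We refer to the elements of $V$, when regarded as inputs, as \emph{packets}. Given a word $w$, we write $w_{[i,j]} = w_i \dots w_j$, which is the empty word if $j < i$. Given a function $f$ and a subset $W$ of its domain, $f\ms{W}$ denotes the \emph{multiset} of values of $f$ on $W$. A function $f \colon V \to \mathbb{Z}_k^m$ is \emph{uniform on $W$} if every word of length $m$ appears exactly $|W|/k^m$ times in $f\ms{W}$.

An \emph{input class of depth $a$} is the set of all words in $V$ with prescribed last $a$ letters. An \emph{output class of depth $a$} is the set of all words with prescribed first $a$ letters. Either one has size $k^{n-a}$. An \emph{input set of depth $a$} is a union of input classes of depth $a$, and \emph{output sets} are defined in the same way. Note that a set of depth $a$ is also a set of depth $a'$ whenever $a \le a' \le n$.

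\subsection{Routings}

We use the standard description of the network by words (compare the balanced matrices in \cite{lt}). Suppose that a permutation $\pi$ of $V$ is a composition of $d \ge n$ stages. Each stage deletes the first letter from the current position of a packet and appends a new one. Writing down a packet $x$ followed by all the appended letters, we obtain a word
\begin{equation} \label{eq:trace}
  x \; y(x) \; \pi(x), \qquad \text{where } y(x) \in \mathbb{Z}_k^{d-n}.
\end{equation}
The position of $x$ after $s$ stages consists of the letters $s+1, \dots, s+n$ of this word. Hence every \emph{window} of $n$ consecutive letters in \eqref{eq:trace}, viewed as a function of $x$, is a bijection $V \to V$. We call a function $y$ with this property a \emph{routing of $\pi$ with $d$ stages}. Conversely, the consecutive windows of a routing express $\pi$ as a composition of $d$ stages.

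To treat both theorems at once we write $d = 2n-1+t$ with $t \in \{0,1\}$, so that $y(x)$ has $n-1+t$ letters. The next lemma is the only property of routings that our lower bounds use.

\begin{lemma} \label{lem:uniform}
  Let $y$ be a routing of $\pi$ with $2n-1+t$ stages, and let $1 \le i \le j \le n-1+t$. Then $y_{[i,j]}$ is uniform on every input set of depth $n-j$, and on $\pi^{-1}(Z)$ for every output set $Z$ of depth $i-t$.
\end{lemma}
\begin{proof}
  The window ending with $y_j$ is $x_{[j+1,n]}\, y_{[1,j]}$. As it is a bijection, $y_{[1,j]}$ takes every value exactly once on each input class of depth $n-j$. The window starting with $y_i$ is $y_{[i,n-1+t]}\, \pi(x)_{[1,i-t]}$. Thus $y_{[i,n-1+t]}$ takes every value exactly once on the preimage of each output class of depth $i-t$. Uniformity is preserved by passing to the subword $y_{[i,j]}$ and by taking disjoint unions.
\end{proof}

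\subsection{Auxiliary bipartite graph $\calB_\pi(a,b)$}

\begin{definition}
  The bipartite multigraph $\calB_\pi(a,b)$ has the input classes of depth $a$ as one vertex class and the output classes of depth $b$ as the other. Each packet $x$ contributes one edge, which joins the input class containing $x$ to the output class containing $\pi(x)$.
\end{definition}

In this language, Lemma \ref{lem:uniform} says that $y_{[i,j]}$ is an edge colouring of $\calB_\pi(n-j,i-t)$ in which every vertex sees all colours equally often. Each colour class is then a spanning subgraph with prescribed degrees, and it plays the role of a perfect matching. By K\H{o}nig's edge colouring theorem, any one of these graphs has such a colouring. An obstruction must therefore set different intervals $[i,j]$ against each other.

\section{Splitting and subdividing} \label{sec:operations}

For comparison, let us recall the two operations from \cite{fn}. To \emph{split} a vertex $v$, distribute its edges between two new vertices and join both of them to a third new vertex. A perfect matching still uses exactly one of the old edges at $v$, although these no longer share an endpoint. To \emph{subdivide} an edge, replace it by a path of odd length. A perfect matching then contains either all the odd-numbered edges of the path or none of them, so the state of one edge is copied to many.

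Throughout this section $y$ is a routing of $\pi$ with $2n-1+t$ stages and $1 \le i \le j \le n-1+t$. Our version of splitting is the following lemma, in which the edge set $T$ behaves like the set of edges at a single vertex.

\begin{lemma}[Splitting] \label{lem:split}
  Let $X$ be an input set of depth $n-j$ and $Z$ an output set of depth $i-t$. Suppose that one of the sets $X$ and $\pi^{-1}(Z)$ contains the other, and let $T$ be their difference. Then $y_{[i,j]}$ is uniform on $T$.
\end{lemma}
\begin{proof}
  By Lemma \ref{lem:uniform} it is uniform on both $X$ and $\pi^{-1}(Z)$. Subtract the two counts.
\end{proof}

To subdivide, we start with a permutation $\phi$ whose auxiliary graph has many components, and redirect a few packets so that they link these components. Each component then acts as an inner edge of a subdividing path, and passes on the colours which enter it.

\begin{lemma}[Subdivision] \label{lem:subdivide}
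  Let $\pi = \phi \circ \sigma$ for permutations $\phi$ and $\sigma$ of $V$, and let $U$ be the set of packets moved by $\sigma$. If $W$ is an input set of depth $n-j$ and $\phi(W)$ is an output set of depth $i-t$, then
  $$
    y_{[i,j]}\ms{W \cap U} = y_{[i,j]}\ms{\sigma^{-1}(W \cap U)}.
  $$
\end{lemma}
\begin{proof}
  The sets $W$ and $\pi^{-1}(\phi(W)) = \sigma^{-1}(W)$ have the same size, and $y_{[i,j]}$ is uniform on both by Lemma \ref{lem:uniform}. Thus $y_{[i,j]}\ms{W} = y_{[i,j]}\ms{\sigma^{-1}(W)}$. Now remove $W \setminus U$ from both sets.
\end{proof}

We need a single $\phi$ which provides such components for many intervals at once.

\begin{definition}
  A bijection $\phi$ from an input set of depth $c$ to an output set of depth $c$ is \emph{$c$-cellular} if it maps each input class of depth $c$ in its domain onto an output class of depth $c$.
\end{definition}

If $\phi \colon V \to V$ is $c$-cellular, then the image of an input set of depth at most $c$ is an output set of depth $c$. Likewise, the preimage of an output set of depth at most $c$ is an input set of depth $c$.

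\begin{lemma} \label{lem:constant}
  Let $1 \le a, b \le c$, and suppose $n \ge 2c-1+t$ and $n \ge a+b+t$. Let $\pi = \phi \circ \sigma$, where $\phi$ is $c$-cellular and $\sigma$ is a single cycle on a set $U$, fixing all other packets. Suppose that the elements of $U$ lie in distinct input classes of depth $a$, and their images under $\phi$ lie in distinct output classes of depth $b$. Then $y_{[b+t,n-a]}$ is constant on $U$.
\end{lemma}
\begin{proof}
  Fix $u \in U$ and a position $s$ with $b+t \le s \le n-a$. Since $(n-s) + (s-t) \ge 2c-1$, we have $n-s \ge c$ or $s-t \ge c$. In the first case, let $W$ be the preimage under $\phi$ of the output class of depth $b$ containing $\phi(u)$. In the second, let $W$ be the input class of depth $a$ containing $u$. In both cases $W$ is an input set of depth $n-s$, its image $\phi(W)$ is an output set of depth $s-t$, and $W \cap U = \{u\}$. Lemma \ref{lem:subdivide} with $i = j = s$ gives $y_s(u) = y_s(\sigma^{-1}(u))$. As $\sigma$ is a single cycle, $y_s$ is constant on $U$.
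\end{proof}

\subsection{Embedding a split vertex}

The last ingredient shows that a split vertex can be placed inside a cellular map, with freedom to prescribe the endpoints of several of its edges.

\begin{lemma} \label{lem:embed}
  Let $1 \le b \le a \le c \le n$ and $r \le \min\{k^{a-b}+1,\, k^{c-a}\}$. Let $X$ be an input set of depth $a$ and $Z$ an output set of depth $b$ with $|X| = |Z| \ge k^{n-b} + k^{n-a}$. Suppose we are given
  \begin{itemize}
    \item an output class $Z_0 \subseteq Z$ of depth $b$,
    \item distinct input classes $X^1, \dots, X^r \subseteq X$ of depth $a$, and
    \item disjoint output classes $Z^1, \dots, Z^r \subseteq Z \setminus Z_0$ of depth at most $c$.
  \end{itemize}
  Then there exist a $c$-cellular bijection $\phi \colon X \to Z$, packets $u_h \in X^h$ with $\phi(u_h) \in Z^h$ for $1 \le h \le r$, and an input set $S \subseteq X$ of depth $a$ such that
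  $$
    |S| = k^{n-b} + k^{n-a} \qquad \text{and} \qquad \phi^{-1}(Z_0) \cup \{u_1, \dots, u_r\} \subseteq S.
  $$
  The same holds with the roles of inputs and outputs exchanged.
\end{lemma}
\begin{proof}
  Let $S$ be the union of $k^{a-b}+1$ input classes of depth $a$ in $X$, including $X^1, \dots, X^r$. Call a class of depth $c$ a \emph{cell}. We match the input cells in $X$ with the output cells in $Z$ as follows. First, for each $h$ match one cell in $X^h$ with one cell in $Z^h$, and pick $u_h$ in the former. The set $S$ consists of $k^{c-b} + k^{c-a}$ cells, so at least $k^{c-b}$ of them are still unmatched. Match $k^{c-b}$ of these with the $k^{c-b}$ cells of $Z_0$, and then match all the remaining cells arbitrarily. Let $\phi$ be any bijection which maps each cell onto its partner.

  Reversing words exchanges input and output classes, which gives the last assertion.
\end{proof}

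\section{Networks with $2n-1$ stages} \label{sec:warmup}

In this section we prove Theorem \ref{thm:conjecture}. The template is very simple: a vertex with more edges of one colour than it is allowed to have. Subdivision forces the packets on a cycle to share a colour, but only if they start in distinct classes. Splitting lets us do this while they all still count towards the same vertex.

\begin{proof}[Proof of Theorem \ref{thm:conjecture}]
  Set
  $$
    (a,b,c) = \begin{cases} (3,2,5) & \text{if } k = 2, \\ (1,1,2) & \text{if } k \ge 3, \end{cases}
    \qquad \text{and} \qquad r = k^{b-1}+1.
  $$
  Thus $r = 3$ if $k = 2$, and $r = 2$ otherwise. In both cases we have
  $$
    r \le \min\{k^a,\; k^b - 1,\; k^{a-b}+1,\; k^{c-a}\} \qquad \text{and} \qquad n \ge 2c-1 \ge a+b.
  $$

  \medskip \noindent \textbf{Construct $\pi$.}
  Choose distinct input classes $X^1, \dots, X^r$ of depth $a$ and distinct output classes $Z_0, Z^1, \dots, Z^r$ of depth $b$. Lemma \ref{lem:embed} with $X = Z = V$ gives a $c$-cellular permutation $\phi$, a set of packets $U = \{u_1, \dots, u_r\}$ and an input set $S$. Let $\sigma$ be the cycle $(u_1 \; \dots \; u_r)$ and set $\pi = \phi \circ \sigma$.

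  \medskip \noindent \textbf{No routing exists.}
  Suppose that $y$ is a routing of $\pi$ with $2n-1$ stages, so $t = 0$. By Lemma \ref{lem:constant}, all $r$ packets in $U$ have the same word $y_{[b,n-a]}$.

  On the other hand, $\phi^{-1}(Z_0)$ is disjoint from $U$, hence $\pi^{-1}(Z_0) = \phi^{-1}(Z_0) \subseteq S$. The set $T = S \setminus \pi^{-1}(Z_0)$ contains $U$ and has size $k^{n-a}$. By Lemma \ref{lem:split} with $[i,j] = [b,n-a]$, every word appears in $y_{[b,n-a]}\ms{T}$ exactly
  $$
    k^{n-a} / k^{n-a-b+1} = k^{b-1} = r-1
  $$
  times. This is a contradiction.
\end{proof}

\section{Networks with $2n$ stages} \label{sec:main}

In this section we prove Theorem \ref{thm:main}. The previous argument does not survive the extra stage. A split vertex which uses an output class of depth $b$ now admits $k^b$ edges of each colour, and there are only $k^b$ output classes of that depth in which to place the copies of an edge. We get around this by letting the two ends of the word $y$ constrain each other. The plan is as follows.

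\begin{enumerate}
  \item Cut $y$, apart from its first and last four letters, into a short left block $\alpha$, a middle block $\mu$ and a short right block $\beta$. A single cycle of packets makes $\mu$ constant, as before.

  \item The template consists of eight packets $P_g$ and $Q_g$, where $g \in \{1,2,3,4\}$ is read modulo $4$. We force
  $$
    \alpha(P_g) = \alpha(Q_g) \qquad \text{and} \qquad \beta(P_g) = \beta(Q_{g-1}),
  $$
  and we force the $P_g$ and the $Q_g$ to carry the same multiset of pairs $(\alpha,\beta)$. If $\alpha$ is injective on the $P_g$, these conditions imply that $\beta$ is constant on them.

  \item We subdivide the four edges $P_g$ \emph{as a bundle}, which makes many copies of their multiset of $\alpha$-values, and place the copies at one split vertex. As different edges of the bundle may share a class, there are enough copies to force $\alpha$ to be injective. A second split vertex, with inputs and outputs exchanged, prevents $\beta$ from being constant.
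\end{enumerate}

For the rest of the section let $n \ge 32$, and set
$$
  m = k^4, \qquad p = \lfloor m/2 \rfloor + 1, \qquad q = m - p - 2.
$$
For $k = 2$ these values are $16$, $9$ and $5$. Since $m \ge 16$ we have
\begin{equation} \label{eq:parameters}
  2p > m, \qquad 4q \ge 2m - 12 > m, \qquad 4 \le q \le p, \qquad 4p \le k^6.
\end{equation}
As $(p+1) + (q+1) = m$, we can list the input and the output classes of depth $4$ as
$$
  X_0, \dots, X_p,\ X'_0, \dots, X'_q \qquad \text{and} \qquad Z_0, \dots, Z_p,\ Z'_0, \dots, Z'_q,
$$
respectively. Set $X = X_0 \cup \dots \cup X_p$ and $Z = Z_0 \cup \dots \cup Z_p$. The following lemma places the two split vertices. We prove it in Section \ref{sec:host}.

\begin{lemma} \label{lem:host}
  There exist a $16$-cellular permutation $\phi$ of $V$ with $\phi(X) = Z$, and packets $u_{g,\ell}$ $(1 \le g \le 4,\ 1 \le \ell \le p)$ and $v_{g,\ell}$ $(1 \le g \le 4,\ 1 \le \ell \le q)$, with the following properties.
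  \begin{enumerate}[\rm (P1)]
    \item We have $u_{g,\ell} \in X_g$ and $\phi(u_{g,\ell}) \in Z_\ell$, while $v_{g,\ell} \in X'_\ell$ and $\phi(v_{g,\ell}) \in Z'_g$.
    \item These $4(p+q)$ packets lie in distinct input classes of depth $10$, and their images under $\phi$ lie in distinct output classes of depth $10$.
    \item Some input set $S$ of depth $10$ and size $k^{n-4} + k^{n-10}$ contains $\phi^{-1}(Z_0)$ and all the packets $u_{g,\ell}$.
    \item Some output set $S'$ of depth $10$ and size $k^{n-4} + k^{n-10}$ contains $\phi(X'_0)$ and all the images $\phi(v_{g,\ell})$.
  \end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  By Lemma \ref{lem:three} in the appendix, three passes suffice. It remains to find a permutation which has no routing with $2n$ stages.

  \medskip \noindent \textbf{Construct $\pi$.}
  Apply Lemma \ref{lem:host} and let $U$ be the set of all $4(p+q)$ packets which it provides. Let $\sigma$ be the cycle on $U$ given by
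  $$
    u_{g,1} \to \dots \to u_{g,p} \to v_{g,1} \to \dots \to v_{g,q} \to u_{g+1,1},
  $$
  with $g$ read modulo $4$, and set $\pi = \phi \circ \sigma$. The packets of the template are $P_g = u_{g,p}$ and $Q_g = v_{g,q}$. It is convenient to also write $v_{g,0} = P_g$ and $u_{g,0} = Q_{g-1}$, so that
  \begin{equation} \label{eq:predecessor}
    \sigma^{-1}(u_{g,\ell}) = u_{g,\ell-1} \qquad \text{and} \qquad \sigma^{-1}(v_{g,\ell}) = v_{g,\ell-1} \qquad \text{for } \ell \ge 1.
  \end{equation}
  Define the \emph{bundles}
  $$
    C_\ell = \{u_{1,\ell}, \dots, u_{4,\ell}\} \quad (0 \le \ell \le p), \qquad C'_\ell = \{v_{1,\ell}, \dots, v_{4,\ell}\} \quad (0 \le \ell \le q).
  $$
  In particular, $P = \{P_1, \dots, P_4\}$ equals both $C_p$ and $C'_0$, while $Q = \{Q_1, \dots, Q_4\}$ equals both $C_0$ and $C'_q$.

  Suppose that $y$ is a routing of $\pi$ with $2n$ stages, so $t = 1$, and set
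  $$
    \alpha = y_{[5,10]}, \qquad \mu = y_{[11,n-10]}, \qquad \beta = y_{[n-9,n-4]}.
  $$
  We reach a contradiction in three phases.

  \medskip \noindent \textbf{Phase 1.}
  We first collect the equalities forced by subdivision.

  \begin{claim} \label{claim:equalities}
    The following holds.
    \begin{enumerate}[\rm (i)]
      \item $\mu$ is constant on $U$.
      \item $\alpha\ms{C_\ell} = \alpha\ms{P}$ for $0 \le \ell \le p$, and $\alpha(P_g) = \alpha(Q_g)$ for every $g$.
      \item $\beta\ms{C'_\ell} = \beta\ms{P}$ for $0 \le \ell \le q$, and $\beta(P_g) = \beta(Q_{g-1})$ for every $g$.
      \item $(\alpha,\beta)\ms{P} = (\alpha,\beta)\ms{Q}$.
    \end{enumerate}
  \end{claim}
  \begin{proof}
    Part (i) follows from (P2) and Lemma \ref{lem:constant} with $a = b = 10$ and $c = 16$. The remaining parts are applications of Lemma \ref{lem:subdivide}, in which we read off $W \cap U$ from (P1) and its preimage under $\sigma$ from \eqref{eq:predecessor}.

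    For (ii) we take $[i,j] = [5,10]$. The preimage under $\phi$ of an output class of depth $4$ is an input set of depth $16 \le n-10$, so it may serve as $W$. If $W = \phi^{-1}(Z_\ell)$ with $1 \le \ell \le p$, then $W \cap U = C_\ell$ and we obtain $\alpha\ms{C_\ell} = \alpha\ms{C_{\ell-1}}$. If $W = \phi^{-1}(Z'_g)$ with $1 \le g \le 4$, then $W \cap U = \{v_{g,1}, \dots, v_{g,q}\}$ and we obtain
    $$
      \alpha\ms{\{v_{g,1}, \dots, v_{g,q}\}} = \alpha\ms{\{v_{g,0}, \dots, v_{g,q-1}\}}.
    $$
    Cancelling the common packets leaves $\alpha(Q_g) = \alpha(P_g)$.

    For (iii) we take $[i,j] = [n-9,n-4]$. The image under $\phi$ of an input class of depth $4$ is an output set of depth $16 \le n-10$, so any such class may serve as $W$. If $W = X'_\ell$ with $1 \le \ell \le q$, then $W \cap U = C'_\ell$ and we obtain $\beta\ms{C'_\ell} = \beta\ms{C'_{\ell-1}}$. If $W = X_g$ with $1 \le g \le 4$, then $W \cap U = \{u_{g,1}, \dots, u_{g,p}\}$. The same cancellation leaves $\beta(u_{g,p}) = \beta(u_{g,0})$, that is, $\beta(P_g) = \beta(Q_{g-1})$.

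    For (iv) we take $[i,j] = [5,n-4]$ and $W = X$. This is allowed, as both $X$ and $\phi(X) = Z$ have depth $4$. Here $W \cap U = C_1 \cup \dots \cup C_p$, and its preimage under $\sigma$ is $C_0 \cup \dots \cup C_{p-1}$. After cancelling we get $y_{[5,n-4]}\ms{P} = y_{[5,n-4]}\ms{Q}$, which implies (iv).
  \end{proof}

  \medskip \noindent \textbf{Phase 2.}
  Next, we use the two split vertices.

  \begin{claim} \label{claim:capacities}
    On the set $P$, the function $\alpha$ is injective and the function $\beta$ is not constant.
  \end{claim}
  \begin{proof}
    By (P1), the set $\phi^{-1}(Z_0)$ is disjoint from $U$. Hence it equals $\pi^{-1}(Z_0)$, and (P3) shows that $T = S \setminus \pi^{-1}(Z_0)$ has size $k^{n-10}$ and contains $C_1, \dots, C_p$. The word $y_{[5,n-10]} = \alpha\mu$ has length $n-14$. By Lemma \ref{lem:split}, it takes each value exactly $k^4 = m$ times on $T$. Suppose that two packets in $P$ have the same value of $\alpha$. By Claim \ref{claim:equalities}(ii), this value appears at least twice in each of $C_1, \dots, C_p$. As $\mu$ is constant on $U$, some value of $\alpha\mu$ then appears at least $2p > m$ times on $T$, which is impossible.

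    Similarly, $X'_0$ is disjoint from $U$, so $\pi(X'_0) = \phi(X'_0) \subseteq S'$ by (P4). Thus $T' = \pi^{-1}(S') \setminus X'_0$ has size $k^{n-10}$. It contains $C'_0, \dots, C'_{q-1}$, because $\pi(v_{g,\ell-1}) = \phi(v_{g,\ell}) \in S'$ for $1 \le \ell \le q$. By Lemma \ref{lem:split}, the word $y_{[11,n-4]} = \mu\beta$ takes each value exactly $m$ times on $T'$. If $\beta$ were constant on $P$, then by Claim \ref{claim:equalities}(i) and (iii) the word $\mu\beta$ would be constant on $4q > m$ packets of $T'$. This is again impossible.
  \end{proof}

  \medskip \noindent \textbf{Phase 3.}
  Fix $g$. By Claim \ref{claim:equalities}(iv), there is an index $h$ with $\alpha(Q_g) = \alpha(P_h)$ and $\beta(Q_g) = \beta(P_h)$. We also have $\alpha(Q_g) = \alpha(P_g)$, and $\alpha$ is injective on $P$, so $h = g$. Together with Claim \ref{claim:equalities}(iii) this gives
  $$
    \beta(P_g) = \beta(Q_g) = \beta(P_{g+1}).
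  $$
  As $g$ was arbitrary, $\beta$ is constant on $P$, contrary to Claim \ref{claim:capacities}.
\end{proof}

\subsection{Proof of Lemma \ref{lem:host}} \label{sec:host}

\begin{proof}
  We define $\phi$ separately on $X$ and on its complement, using Lemma \ref{lem:embed} with $(a,b,c) = (10,4,16)$. For these parameters the lemma allows any $r \le k^6$.

  Every class of depth $4$ contains $k^6 \ge 4p$ classes of depth $10$. We can therefore choose, for $1 \le g \le 4$ and $1 \le \ell \le p$, pairwise distinct input classes $X^{g,\ell} \subseteq X_g$ and pairwise distinct output classes $Z^{g,\ell} \subseteq Z_\ell$, all of depth $10$. Note that $|X| = |Z| = (p+1)k^{n-4}$, and that none of the chosen output classes meets $Z_0$. Lemma \ref{lem:embed} with $r = 4p$ gives a $16$-cellular bijection $\phi \colon X \to Z$, packets $u_{g,\ell} \in X^{g,\ell}$ with $\phi(u_{g,\ell}) \in Z^{g,\ell}$, and a set $S$ as in (P3).

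  For the complement, choose for $1 \le g \le 4$ and $1 \le \ell \le q$ pairwise distinct input classes of depth $10$ inside $X'_\ell$, and pairwise distinct output classes of depth $10$ inside $Z'_g$. Apply Lemma \ref{lem:embed} with inputs and outputs exchanged, with $r = 4q$, and with $X'_0$ in the role of $Z_0$. The inverse of the resulting map is a $16$-cellular bijection $\phi \colon V \setminus X \to V \setminus Z$. The lemma also gives the packets $v_{g,\ell}$, which lie in the chosen input classes and are mapped into the chosen output classes, and a set $S'$ as in (P4).

  Properties (P1) and (P2) hold by the choice of the classes of depth $10$.
\end{proof}

\section{Concluding remarks}

Theorem \ref{thm:main} determines the number of passes through the omega network, but not the number of single stages. For $n \ge 32$ we now know that $d(k,n)$ lies between $2n+1$ and $3n - O(1)$, and the main remaining question is whether $d(k,n) - 2n$ is bounded. Our template does not go further. With one more stage, a split vertex admits $k$ times as many edges of each colour, so the argument no longer forces $\alpha$ to be injective. Once two of the packets $P_g$ may share a value of $\alpha$, the conditions in Claim \ref{claim:equalities} have solutions in which $\beta$ is not constant.

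We did not try to optimise the constant $32$. For the original binary conjecture, the only cases left undecided by Theorem \ref{thm:conjecture} and the earlier positive results are $5 \le n \le 8$.

Finally, our permutations are very far from typical, since their auxiliary graphs have many small edge cuts. It would be interesting to know whether a uniformly random permutation can be routed in two passes with high probability.

\appendix

\section{Three passes suffice}

The following fact is known (see \cite{parker,lt} for $k = 2$). The proof combines the usual routing of the Bene\v{s} network with a linear change of coordinates, in the spirit of \cite{lt}.

\begin{lemma} \label{lem:three}
  For all $k, n \ge 2$ we have $d(k,n) \le 3n$.
\end{lemma}
\begin{proof}
  Let $\pi$ be a permutation of $V$ and write $z = \pi(x)$. We first find functions $f_1, \dots, f_n \colon V \to \mathbb{Z}_k$ such that, for each $0 \le s \le n$, both maps
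  \begin{equation} \label{eq:benes}
    x \mapsto (f_{[1,s]},\, x_{[s+1,n]}) \qquad \text{and} \qquad x \mapsto (f_{[1,s]},\, z_{[1,n-s]})
  \end{equation}
  are bijections. This holds for $s = 0$. Given $f_1, \dots, f_{s-1}$, form the bipartite multigraph in which each packet joins its value of $(f_{[1,s-1]}, x_{[s+1,n]})$ on one side to its value of $(f_{[1,s-1]}, z_{[1,n-s]})$ on the other. It is $k$-regular, and we take $f_s$ to be a proper $k$-edge-colouring, which exists by K\H{o}nig's theorem.

  Working in $\mathbb{Z}_k$, set $e_i = \sum_{j=1}^{i} \binom{i-1}{j-1} f_j$ for $1 \le i \le n$. We claim that every window of the word
  $$
    x_1 \dots x_n \;\; f_1 \dots f_n \;\; e_n \dots e_1 \;\; z_1 \dots z_n
  $$
  is a bijection. The windows $x_{[s+1,n]}\, f_{[1,s]}$ are covered by \eqref{eq:benes}. So are the windows $e_s \dots e_1\, z_{[1,n-s]}$, because $(e_1, \dots, e_s)$ is obtained from $(f_1, \dots, f_s)$ by a unitriangular matrix. The remaining windows are $f_{[s+1,n]}\, e_n \dots e_{n-s+1}$. In these, the coefficients of $f_1, \dots, f_s$ in $e_{n-s+1}, \dots, e_n$ form the matrix with entries $\binom{n-s+i}{j}$, where $0 \le i,j < s$. Subtracting consecutive rows and using Pascal's rule shows, by induction on the size of the matrix, that its determinant is $1$. Hence the window determines $f_{[1,n]}$, and therefore $x$. This gives a routing of $\pi$ with $3n$ stages.
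\end{proof}

\end{document}
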